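\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\wt}{\widetilde}

\title{Four-manifolds with \(n\) vertices and\\ second Betti number of order \(n^3\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the smooth surface of even degree \(d\ge6\) in \(\CP^3\) has a
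simplicial triangulation with \(12d\) vertices. Its second Betti number is
\(d^3-4d^2+6d-2\), so K\"uhnel's inequality, the four-dimensional analogue of
Heawood's bound, is sharp up to a constant factor. The largest Euler
characteristic and the largest number of facets of a triangulated
\(4\)-manifold on \(n\) vertices are therefore both of order \(n^3\). We also
deduce that the least number of vertices of the standard PL manifold
\(\#_k(S^2\times S^2)\) is of order \(k^{1/3}\). The construction lifts a
decomposition of \(S^2\times S^2\) into twelve balls to the Fermat surface.
All intersections of the lifted balls are balls, apart from a family of solid
tori. Cutting half of the balls into three sectors removes these exceptions,
and the triangulation is the nerve of the resulting cover.
\end{abstract}

\section{The vertex problem and the main result}\label{sec:main}

K\"uhnel showed that a combinatorial \(4\)-manifold \(M\) with \(n\) vertices
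satisfies
\begin{equation}\label{eq:kuhnel}
 10\bigl(\chi(M)-2\bigr)\le\binom{n-4}{3};
\end{equation}
see~\cite[Chapter~4]{Kuhnel}. Here a combinatorial \(4\)-manifold is a finite
connected simplicial complex whose vertex links are PL \(3\)-spheres. Its
\(4\)-simplices are called pentachora, and \(f_j\) is its number of
\(j\)-simplices. The inequality leaves room for an Euler characteristic of
order \(n^3\), but the earlier infinite families known to us reach only order
\(n^2\). We attain the cubic order with the Fermat surfaces
\begin{equation}\label{eq:fermat}
 X_d=\{z_0^d+z_1^d+z_2^d+z_3^d=0\}\subset\CP^3,
\end{equation}
each given the PL structure induced by its smooth structure.

\begin{theorem}\label{thm:main}
For every even \(d\ge6\), the surface \(X_d\) is PL homeomorphic to a
combinatorial \(4\)-manifold \(K_d\) with \(12d\) vertices. The face vector of
\(K_d\) is
\[
 \bigl(12d,\ \ \tfrac{57}{2}d^2+18d,\ \ 10d^3+74d^2+12d,\ \
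 15d^3+\tfrac{165}{2}d^2,\ \ 6d^3+33d^2\bigr).
\]
\end{theorem}

Every smooth surface of degree \(d\) in \(\CP^3\) is diffeomorphic to \(X_d\).
It is simply connected, it is spin for even \(d\), and its Euler
characteristic and signature are
\begin{equation}\label{eq:invariants}
 \chi(X_d)=d^3-4d^2+6d,\qquad \sign(X_d)=-\tfrac13d(d^2-4)
\end{equation}
\cite[Section~1.3]{GS}. By \eqref{eq:kuhnel}, no triangulation of \(X_d\) has
fewer than \(60^{1/3}d-O(1)\) vertices, and \(60^{1/3}>3.9\).

\begin{corollary}[The order of growth]\label{cor:growth}
Let \(\chi_{\max}(n)\) and \(f_{\max}(n)\) be the largest Euler characteristic
and the largest number of pentachora of a combinatorial \(4\)-manifold with
\(n\ge6\) vertices. Then
\[
 \frac{n^3}{1728}-O(n^2)\le\chi_{\max}(n)\le\frac{n^3}{60},
 \qquad
 \frac{n^3}{288}-O(n^2)\le f_{\max}(n)\le\frac{n^3}{10}.
\]
The lower bounds hold already for simply connected manifolds.
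\end{corollary}

\begin{proof}
The Dehn--Sommerville equations of a combinatorial \(4\)-manifold are
\begin{equation}\label{eq:DS}
 f_2=4f_1-10f_0+10\chi,\qquad 2f_3=5f_4,\qquad f_4=2f_1-6f_0+6\chi.
\end{equation}
The upper bounds follow from \eqref{eq:kuhnel}, \eqref{eq:DS} and
\(f_1\le\binom n2\). For the lower bounds, take the largest even \(d\) with
\(12d\le n\), and add the missing vertices to \(K_d\) by stellar subdivisions
of pentachora.
\end{proof}

Write \(v(M)\) for the least number of vertices of a combinatorial manifold PL
homeomorphic to \(M\). For a surface of genus \(k\) the corresponding number
has order \(k^{1/2}\). The next two statements, proved in
Section~\ref{sec:sums}, are four-dimensional counterparts of this fact.

\begin{corollary}\label{cor:sums}
For each closed connected PL \(4\)-manifold \(M\), as \(k\to\infty\),
\[
 (120k)^{1/3}-O(1)\ \le\ v\bigl(M\,\#\,k(S^2\times S^2)\bigr)\ \le\
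 24k^{1/3}+O(k^{2/9}).
\]
\end{corollary}

\begin{corollary}\label{cor:types}
There is a constant \(C\) with the following property. Every closed simply
connected smooth \(4\)-manifold \(M\) with
\(\beta_2(M)\ge3\,|\sign(M)|+2\) is homeomorphic to a combinatorial manifold
with at most \(C\beta_2(M)^{1/3}\) vertices.
\end{corollary}

\paragraph{Proof strategy.}
We construct the cell decomposition dual to \(K_d\). It suffices to cover
\(X_d\) by \(12d\) balls so that every nonempty intersection is a single ball
with the expected boundary. Put \(d=2r\). Taking \(r\)th powers of the
coordinates makes \(X_d\) an abelian branched cover of the quadric
\(S^2\times S^2\), of degree \(r^3\). The construction has three stages:
\begin{equation}\label{eq:stages}
 12\text{ regions in }S^2\times S^2
 \ \xrightarrow{\ \text{lift}\ }\
 6d\text{ regions in }X_d
 \ \xrightarrow{\ \text{cut}\ }\
 12d\text{ pieces in }X_d .
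\end{equation}
Each region of the quadric surrounds one crossing of the branch curves
(Section~\ref{sec:quadric}). It therefore has only \(r\) lifts, although a
general point has \(r^3\). The essential property of these particular regions
is that intersections of their lifts are connected (Section~\ref{sec:lift}).
Some of the intersections are solid tori. There are \(3d^2/2\) of these, but
\(6d\) additional pieces suffice to cut all of them into balls
(Section~\ref{sec:cut}). Section~\ref{sec:nerve} passes to the nerve.

\paragraph{Relation to earlier work.}
The census of Burke, Burton and Spreer~\cite{BBS} asks which \(4\)-manifolds
have triangulations of a given small size. Faber and Murphy~\cite{FM} finish
its classification of homotopy spheres with four pentachora, working through a
simplicial model with 39 vertices. We consider how much topology a
triangulation of a given size can carry as the size grows. When size is the
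number of pentachora, the growth is linear: \(\beta_2\) is at most the number
of triangles, and Spreer and Tobin~\cite{ST} give generalized triangulations
of the standard simply connected sums with \(2\beta_2+2\) pentachora. When
size is the number of vertices of a simplicial complex, even the exponent was,
to our knowledge, undetermined.

For surfaces the vertex problem was solved exactly by Ringel~\cite{Ringel} and
by Jungerman and Ringel~\cite{JR}. In dimension four, we know of equality in
\eqref{eq:kuhnel} only for the boundary of the \(5\)-simplex, the 9-vertex
complex projective plane~\cite{KB} and the 16-vertex K3 surface~\cite{CK}.
Novik and Swartz~\cite{NS} proved K\"uhnel's conjectured extension of
\eqref{eq:kuhnel} to manifolds of all even dimensions. On the constructive
side, the product of two vertex-minimal surfaces of genus \(g\) has \(O(g)\)
vertices and \(\beta_2=4g^2+2\), which gives the quadratic order mentioned
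above.

Branched covers are a classical source of dense triangulations of surfaces.
In particular, the Fermat curve of degree \(d\) has a triangulation with
\(3d\) vertices and complete tripartite graph, of the kind studied by Ringel
and Youngs~\cite{RY}. Pham~\cite{Pham} showed that the affine Fermat surface
retracts onto a \(2\)-complex with \(3d\) vertices. These two facts suggested
our construction. The covering of the quadric and the passage from a
decomposition into balls to its nerve are standard. The new steps are the
choice of regions and the cutting of the solid tori.

We do not obtain equality in \eqref{eq:kuhnel}, and we do not treat odd
degrees or higher dimensions. Section~\ref{sec:open} returns to these points.

\section{An auxiliary decomposition of the quadric}\label{sec:quadric}

In Sections~\ref{sec:quadric}--\ref{sec:nerve} all sets and maps are
semialgebraic. In particular, a \emph{ball} is a set semialgebraically
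homeomorphic to a simplex.

\subsection{The quadric and its four conics}

Let \(Y=\{u_0^2+u_1^2+u_2^2+u_3^2=0\}\subset\CP^3\), and let \(\Gamma_i\) be
the conic \(Y\cap\{u_i=0\}\). Write \(S\) for the boundary of the cube
\([-1,1]^3\). Let \(\rho_0\) be the identity of \(\R^3\). For \(a=1,2,3\), let
\(\rho_a\) fix the \(a\)th coordinate and negate the other two.

\begin{lemma}\label{lem:quadric}
There is a homeomorphism \(Y\to S\times S\) which takes each \(\Gamma_i\) to
the graph \(\{(v,w):w=\rho_iv\}\).
\end{lemma}

\begin{proof}
Identify \(\R^4\) with the quaternions, with standard basis
\(e_0=1,e_1,e_2,e_3\). A point of \(Y\) has a representative whose real and
imaginary parts \(p,q\in\R^4\) are orthonormal. This identifies \(Y\) with the
space of oriented \(2\)-planes in \(\R^4\). The classical map
\[
 (p,q)\longmapsto(v,w)=(q\bar p,\,-\bar pq)
\]
identifies that space with the product of two copies of the sphere of unit
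imaginary quaternions.

The map \(h\mapsto vhw\) is an orthogonal involution of trace zero which fixes
\(p\) and \(q\). Its \((-1)\)-eigenspace is therefore the orthogonal complement
of their span. Hence \(u_i=0\) exactly when \(ve_iw=-e_i\), that is, when
\(w=e_i^{-1}ve_i=\rho_iv\). Finally project both spheres radially to \(S\).
This projection commutes with every \(\rho_i\).
\end{proof}

From now on we identify \(Y\) with \(S\times S\).

\subsection{The twelve regions}

For an \emph{axis} \(a\in\{1,2,3\}\) and signs \(s,t\in\{1,-1\}\), define the
\emph{region}
\begin{equation}\label{eq:region}
 R(a,s,t)=\{(v,w)\in S\times S:\ v_a=s,\ \ tw_a\ge0\}.
\end{equation}
It is the product of a square face and a hemisphere. The twelve regions cover
\(Y\). We call \(R(a,s,t)\) and \(R(a,s,-t)\) \emph{opposite}. Regions with the
same axis and different signs \(s\) are disjoint.

Consider a family of regions with a common point. Each axis occurs in it at
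most twice; call the axis \emph{single} or \emph{double} if it occurs once or
twice. The intersection of the family is a product \(E\times J\). Here \(E\) is
the face of the cube specified by the signs \(s\). The set \(J\subset S\) is
defined by \(tw_a\ge0\) for each single axis and \(w_a=0\) for each double
axis. Table~\ref{tab:cells} lists the possibilities. A \emph{cell} is a
connected component of such an intersection.

\begin{table}[htbp]
\centering
\caption{The nonempty intersections of regions in the quadric.}
\label{tab:cells}
\smallskip
\begin{tabular}{@{}ccllc@{}}
\toprule
Single axes & Double axes & \(E\) & \(J\) & Conics met\\
\midrule
1 & 0 & square & disc & 2\\
2 & 0 & edge & disc & 1\\
3 & 0 & vertex & disc & 1 or 0\\
0 & 1 & square & circle & 0\\
1 & 1 & edge & arc & 0\\
2 & 1 & vertex & arc & 0\\
0 & 2 & edge & two points & 0\\
1 & 2 & vertex & point & 0\\
\bottomrule
\end{tabular}
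\end{table}

All cells are balls, except for the six solid tori in which opposite regions
meet. The only disconnected intersections are those of two opposite pairs. A
point of a cell lies on its boundary exactly when \(|v_a|=1\) for an unused
axis or \(w_a=0\) for a single axis. Thus
\begin{equation}\label{eq:boundary}
 \text{the boundary of a cell is the set of its points lying in a further region.}
\end{equation}

On \(\Gamma_i\) we have \(w=\rho_iv\). It follows that \(R(a,s,s)\) meets
exactly \(\Gamma_0\) and \(\Gamma_a\), while \(R(a,s,-s)\) meets exactly the
other two conics. If \(\Gamma_i\) meets every region of a family as above, then
no axis is double and \((v,\rho_iv)\in E\times J\) for all \(v\in E\). So a
conic meets a cell if and only if it meets every region containing that cell.
This gives the last column of the table.

\subsection{A linear chart}\label{sec:chart}

Let \(F=[-1,1]^2\) and \(H=[-2,2]^2\), regarded as squares in \(\C\), and put
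\(P=F\times H\). Read axes modulo \(3\), and set \(b=a+1\) and \(c=a+2\). The
formulas
\begin{equation}\label{eq:chart}
 x=v_b+\mathrm i\,v_c,\qquad y=(2-tw_a)\,(w_b+\mathrm i\,st\,w_c)
\end{equation}
define a homeomorphism \((x,y)\colon R(a,s,t)\to P\). The two conics in the
region become the planes on which
\[
 \xi=y+x\qquad\text{and}\qquad\eta=y-x
\]
vanish. The opposite region meets \(P\) in \(\Theta=F\times\partial H\). The
other neighbouring regions meet it in the eight sets
\begin{equation}\label{eq:neighbours}
 \{\re x=s',\ t'\re y\ge0\},\qquad \{\im x=s',\ t'\im y\ge0\}
 \qquad(s',t'=\pm1).
\end{equation}

Every cell in \(P\) that is not contained in \(\Theta\) is therefore a product
of intervals, and in particular convex. Suppose such a cell meets one of the
planes \(y=\pm x\). The points of that plane with \(x\) in the relative
interior of the first factor satisfy the conditions on \(y\) strictly. Hence
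the plane meets the relative interior of the cell, and does so transversely.
Neither plane meets \(\Theta\).

\section{Lifting the regions to the Fermat surface}\label{sec:lift}

\subsection{The branched covering}

Fix \(d=2r\) with \(r\ge3\). The map
\[
 \pi\colon X_d\to Y,\qquad [z_0:z_1:z_2:z_3]\mapsto[z_0^r:z_1^r:z_2^r:z_3^r],
\]
is a regular covering branched along the four conics. Its group \(G\) is
generated by \(g_0,\dots,g_3\), where \(g_i\) multiplies \(z_i\) by
\(e^{2\pi\mathrm i/r}\). In additive notation, \(g_0+g_1+g_2+g_3=0\), and any
three of the \(g_i\) form a basis of \(G\cong(\Z/r)^3\). The element \(g_i\) is
the monodromy around \(\Gamma_i\), and it fixes \(\pi^{-1}(\Gamma_i)\)
pointwise.

A \emph{lift} of a region or cell is a connected component of its preimage.
The group \(G\) permutes the lifts of a cell \(\sigma\) transitively. Since
\(G\) is abelian, they have a common stabilizer, which we denote by
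\(G_\sigma\).

Let a region \(R\) meet \(\Gamma_i\) and \(\Gamma_j\). The complement of the
two planes in \(P\) has fundamental group \(\Z^2\), generated by their
meridians. These have monodromies \(\pm g_i\) and \(\pm g_j\), so
\(G_R=\langle g_i,g_j\rangle\cong(\Z/r)^2\). In particular \(R\) has \(r\)
lifts, and there are \(12r=6d\) lifted regions in all.

A branched covering is determined by its unbranched part~\cite{Fox}. Each lift
of \(R\) can therefore be identified, over \(R\), with
\begin{equation}\label{eq:model}
 \wt P=\{(\wt\xi,\wt\eta)\in\C^2:\
 \text{the point with }(\xi,\eta)=(\wt\xi^{\,r},\wt\eta^{\,r})
 \text{ lies in }P\}.
\end{equation}
The identification is semialgebraic, because its graph is the closure of a
component of the fiber product of the unbranched parts. Since \(P\) is a convex
neighbourhood of the origin, radial rescaling takes \(\wt P\) to the round
\(4\)-ball and preserves \(\arg\wt\xi\). For smaller cells we use the following
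version of this observation.

\begin{lemma}\label{lem:convex}
Let \(\sigma\) be a convex polytope of dimension \(j+2\). Let \(\zeta\) be a
real affine map from its affine span onto \(\C\) which vanishes at a relative
interior point of \(\sigma\). Then
\[
 \{(p,z)\in\sigma\times\C:\ z^r=\zeta(p)\}
\]
is homeomorphic to the round ball in \(\C\times\R^j\), by a homeomorphism that
preserves \(\arg z\) and takes the preimage of \(\partial\sigma\) to the
boundary sphere.
\end{lemma}

\begin{proof}
Choose affine coordinates \((\zeta,\tau)\in\C\times\R^j\) centred at the given
point. Radial rescaling takes \(\sigma\) to the unit ball and multiplies
\(\zeta\) by a positive function. It lifts to a homeomorphism from our set to
\(\{|z|^{2r}+|\tau|^2\le1\}\) preserving \(\arg z\). Now apply
\((z,\tau)\mapsto(|z|^{r-1}z,\tau)\).
\end{proof}

A ball disjoint from the conics lifts homeomorphically. By
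Section~\ref{sec:chart}, Lemma~\ref{lem:convex} applies to every cell meeting
exactly one conic. Consequently all lifted cells are balls, except for the
lifts of the six solid tori, which are solid tori. Property
\eqref{eq:boundary} holds for lifted cells and lifted regions as well.

\subsection{Connectedness of the intersections}

\begin{lemma}\label{lem:stabilizer}
For every cell \(\sigma\), the group \(G_\sigma\) is the intersection of the
groups \(G_R\) over the regions \(R\) containing \(\sigma\). This intersection
is trivial if those regions include an opposite pair and a third region.
\end{lemma}

\begin{proof}
Clearly \(G_\sigma\) is contained in the intersection. If
\(\{i,j,k,l\}=\{0,1,2,3\}\), then \(g_i,g_j,g_k\) form a basis and
\(g_l=-g_i-g_j-g_k\). Hence
\begin{align}
 \langle g_i,g_j\rangle\cap\langle g_i,g_k\rangle&=\langle g_i\rangle,
 &\langle g_i\rangle\cap\langle g_j,g_k\rangle&=0,\label{eq:groups1}\\
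 \langle g_i,g_j\rangle\cap\langle g_k,g_l\rangle&=\langle g_i+g_j\rangle,
 &\langle g_i+g_j\rangle\cap\langle g_i,g_k\rangle&=0.\label{eq:groups2}
\end{align}
Opposite regions meet complementary pairs of conics, and regions with
different axes meet exactly one conic in common. So \eqref{eq:groups2} proves
the last assertion.

There is nothing more to prove when the intersection is trivial or \(\sigma\)
is a region. By \eqref{eq:groups1} and \eqref{eq:groups2}, two cases remain.

In the first, \(\sigma\) lies in two or three regions with different axes, all
meeting one conic \(\Gamma_i\). The intersection of the groups is then
\(\langle g_i\rangle\). The conic meets \(\sigma\), so \(g_i\) fixes a point of
every lift of \(\sigma\), and \(g_i\in G_\sigma\).

In the second, \(\sigma\) is the solid torus \(\Theta\), and the intersection
is the cyclic group \(\langle g_i+g_j\rangle\) of order \(r\). The loop
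\(\{0\}\times\partial H\) in \(\Theta\) links each of the two planes once. Its
monodromy \(\pm g_i\pm g_j\) lies in \(G_\sigma\) and has order \(r\), so it
generates that cyclic group.
\end{proof}

\begin{proposition}\label{prop:connected}
Every nonempty intersection of lifted regions is a single lifted cell.
\end{proposition}

\begin{proof}
Different lifts of one region are disjoint, so the given lifted regions lie
over distinct regions of \(Y\). Their intersection is a union of lifts of the
cells in which those regions meet. Suppose it contains two lifts
\(\wt\sigma\) and \(g\wt\sigma\) of the same cell. Then \(g\) stabilizes each
of the lifted regions. By Lemma~\ref{lem:stabilizer}, \(g\in G_\sigma\), and
the two lifts coincide.

It remains to consider the disconnected entry of Table~\ref{tab:cells}. After
permuting the axes, the four regions are \(R(1,s_1,\pm1)\) and
\(R(2,s_2,\pm1)\), and they meet in \(E\times\{(0,0,\pm1)\}\). Suppose that the
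intersection of four lifts contains a lift of each component. Fix \(v\) in the
interior of \(E\). The intersection then contains points \(p_+\) and \(p_-\)
over the two points \((v,(0,0,\pm1))\). In \(\{v\}\times S\), these two points
are joined by the arcs
\[
 \gamma_1=\{w_1=0,\ w_2\ge0\},\qquad \gamma_2=\{w_2=0,\ w_1\ge0\},
\]
which miss the conics.

The arc \(\gamma_1\) lies in three of the four regions, including an opposite
pair. Its lift from \(p_+\) stays in the corresponding three lifted regions.
The endpoint of this lift and the point \(p_-\) differ by an element of \(G\)
that stabilizes all three. By Lemma~\ref{lem:stabilizer} that element is
trivial, so the lift ends at \(p_-\). The same holds for \(\gamma_2\).

Thus the loop \(\gamma_1\cup\gamma_2\) has trivial monodromy. But it bounds the
disc \(\{w_1\ge0,\ w_2\ge0\}\), which contains exactly one of the four branch
points \(\rho_iv\). Its monodromy is therefore \(\pm g_i\ne0\), a
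contradiction.
\end{proof}

\section{Cutting the solid tori}\label{sec:cut}

\subsection{The walls}

Call the six regions \(R(a,s,s)\) \emph{diagonal}; they are the regions that
meet \(\Gamma_0\). Each of the six solid tori lies in exactly one diagonal
region. In the chart of a diagonal region \(R=R(a,s,s)\), the conic
\(\Gamma_0\) is \(\{\eta=0\}\) and \(\Gamma_a\) is \(\{\xi=0\}\). Set
\begin{equation}\label{eq:Pi}
 \Pi_R=\{(x,y)\in P:\ \im\xi=0,\ \re\xi\ge0\}.
\end{equation}

\begin{lemma}\label{lem:wall}
Let \(R=R(a,s,s)\).
\begin{enumerate}
\item The only other diagonal region that meets \(\Pi_R\) is \(R(a+1,1,1)\).
\item At a point of \(\Pi_R\), a small change of \(\im y\) alone does not
change the set of regions containing the point.
\end{enumerate}
Moreover, a cell meets \(\Pi_R\) for at most one of the diagonal regions \(R\)
that contain it.
\end{lemma}

\begin{proof}
In the chart of \(R\), the neighbouring diagonal regions are given by
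\eqref{eq:neighbours} with \(t'=s'\). On \(R(a+1,s',s')\) we have
\(s'\re\xi\ge1\), and on \(R(a+2,s',s')\) we have \(s'\im\xi\ge1\). This
proves (1).

On \(\Pi_R\) we have \(\im y=-\im x\). Thus \(|\im y|\le1\), and a small change
of \(\im y\) does not affect whether \(y\in\partial H\). The sign of \(\im y\)
enters \eqref{eq:neighbours} only when \(\im x=\pm1\), and then \(\im y\ne0\).
This proves (2).

Finally, two diagonal regions containing the same cell have different axes.
We may name them \(R\) and \(R'\) so that the axes are \(a\) and \(a+1\). By
(1), \(\Pi_{R'}\) is disjoint from \(R\), and hence from the cell.
\end{proof}

In each lift \(\wt P\) of a diagonal region \(R\), take the three \emph{walls}
\begin{equation}\label{eq:walls}
 \{\wt\xi\in e^{2\pi\mathrm ik/r}\,\R_{\ge0}\},\qquad k=0,1,2.
\end{equation}
They are distinct because \(r\ge3\), and each lies over \(\Pi_R\). They divide
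\(\wt P\) into three closed \emph{sectors}. The \emph{pieces} of \(X_d\) are
these sectors together with the lifts of the six remaining regions. Their
number is
\begin{equation}\label{eq:count}
 3\cdot6r+6r=12d.
\end{equation}

\subsection{Intersections of the pieces}

\begin{proposition}\label{prop:balls}
Every nonempty intersection of pieces is a ball. Its boundary is the set of its
points that lie in a further piece.
\end{proposition}

\begin{proof}
The lifted regions from which the given pieces come meet in a single lifted
cell \(\wt\sigma\), by Proposition~\ref{prop:connected}. Let \(\sigma\) be its
image in \(Y\). By Lemma~\ref{lem:wall}, at most one of these lifted regions
has a wall meeting \(\wt\sigma\). In any other lifted diagonal region of the
family, the connected set \(\wt\sigma\) lies in one sector and misses the other
two.

If no wall of these regions meets \(\wt\sigma\), the intersection of the pieces
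is \(\wt\sigma\). It is not a solid torus, as Case~2 below shows, and the
assertion follows from Section~\ref{sec:lift}. Otherwise we work in the one
lifted region \(\wt P\) whose walls meet \(\wt\sigma\), and write \(\Pi\) for
the set \eqref{eq:Pi}. In view of \eqref{eq:boundary}, it is enough to prove
the following: each nonempty intersection of \(\wt\sigma\) with one or more
sectors is a ball, whose boundary consists of its points on
\(\partial\wt\sigma\) or in another sector.

\smallskip
\emph{Case 1: \(\sigma\) meets the plane \(\xi=0\).}
Either \(\wt\sigma=\wt P\), or Lemma~\ref{lem:convex} applies with
\(\zeta=\xi\). In both cases \(\wt\sigma\) is homeomorphic to a round ball in
\(\C\times\R^j\), with \(\arg\wt\xi\) as the argument of the first coordinate.
The sectors become three ordinary sectors of this ball, and the claim holds.

\smallskip
\emph{Case 2: \(\sigma=\Theta\).}
For each \(x\in F\), the point \(-x\) is interior to the convex square \(H\).
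Hence \((x,y)\mapsto(x,\arg\xi)\) is a homeomorphism
\(\Theta\to F\times S^1\). Both \(\xi\) and \(\eta\) wind once around the
origin along the circle factor. Each lift of \(\Theta\) is therefore its
connected \(r\)-fold cover, and \((x,\arg\wt\xi)\) identifies that lift with
\(F\times S^1\). The three walls meet it in three disjoint meridian discs,
which cut it into three balls. Any two of these balls meet in exactly one of
the discs, and no point lies in all three.

\smallskip
\emph{Case 3: all other cells.}
Now \(\sigma\) is a ball on which \(\xi\ne0\), and it meets \(\Pi\). We first
show that \(\sigma_0=\sigma\cap\Pi\) is a ball which cuts \(\sigma\) into two
balls \(\sigma_+\) and \(\sigma_-\).

Suppose \(\sigma\not\subset\Theta\), so that \(\sigma\) is convex. The convex
set \(\xi(\sigma)\) meets the positive real axis and omits the origin, so it
misses the negative real axis. Thus \(\sigma_0\) is the hyperplane section
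\(\{\im\xi=0\}\) of \(\sigma\). By Lemma~\ref{lem:wall}(2), \(\im\xi\) takes
both signs on \(\sigma\), and the section cuts \(\sigma\) into two convex
polytopes.

Suppose instead that \(\sigma\subset\Theta\). Then \(\sigma=E\times J\), where
\(E\) is a side or corner of \(F\) and \(J\) is an arc or point of
\(\partial H\). The set \(\Pi\cap\Theta\) is the graph of the function
\(x\mapsto2-\mathrm i\im x\) on \(F\). By Lemma~\ref{lem:wall}(2), \(J\) is an
arc, and this function takes no value at an endpoint of \(J\) for \(x\in E\).
Since \(E\) is connected, all these values lie in the interior of \(J\). The
graph over \(E\) therefore cuts \(E\times J\) into two balls.

Next we lift the three sets. If \(\sigma\) misses the plane \(\eta=0\), then
\(\wt\sigma\to\sigma\) is a homeomorphism. If \(\sigma\) meets that plane, then
every region containing \(\sigma\) is diagonal. Lemma~\ref{lem:wall}(1) forces
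\[
 \sigma=\{\re x=1,\ \re y\ge0\}.
\]
The plane \(\eta=0\) meets this cell in the segment \(x=y=1+\mathrm i\tau\),
\(|\tau|\le1\), on which \(\im\xi=2\tau\). It thus meets the relative interior
of each of \(\sigma_0,\sigma_+,\sigma_-\) transversely.
Lemma~\ref{lem:convex}, with \(\zeta=\eta\), shows that their preimages in
\(\wt\sigma\) are balls with the required boundaries.

Finally, \(\sigma\) is simply connected, so \(\wt\xi\) on \(\wt\sigma\) is the
pullback of a continuous \(r\)th root of \(\xi\). The argument of this root is
a constant multiple of \(2\pi/r\) on \(\sigma_0\), and is not a multiple of
\(2\pi/r\) anywhere else on \(\sigma\). By Lemma~\ref{lem:wall}(2), it
increases on one side of \(\sigma_0\) and decreases on the other. Hence
\(\wt\sigma\) meets exactly one wall. Its two halves are its intersections with
the two sectors adjacent to that wall, and it misses the third sector.
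\end{proof}

\section{The nerve and proof of the theorem}\label{sec:nerve}

\subsection{From the pieces to a triangulation}

The nerve of a finite cover \((B_\alpha)\) is the simplicial complex whose
simplices are the nonempty index sets \(I\) for which
\(B_I=\bigcap_{\alpha\in I}B_\alpha\) is nonempty.

\begin{lemma}\label{lem:nerve}
Let \((B_\alpha)\) be a finite cover of a compact semialgebraic set \(X\).
Suppose that every nonempty \(B_I\) is a ball whose boundary is the union of
the sets \(B_J\) with \(J\supsetneq I\). Then \(X\) is semialgebraically
homeomorphic to the nerve.
\end{lemma}

\begin{proof}
Each point of \(X\) is interior to exactly one \(B_I\), namely the one indexed
by all members of the cover that contain it. In the barycentric subdivision of
the nerve, let \(D_I\) be the dual block of \(I\). It is the cone, from the
barycentre of \(I\), over the union of the blocks \(D_J\) with
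\(J\supsetneq I\). We have
\[
 D_J\cap D_{J'}=D_{J\cup J'},\qquad B_J\cap B_{J'}=B_{J\cup J'},
\]
where all these sets are empty if \(J\cup J'\) is not a simplex.

Construct compatible homeomorphisms \(D_I\to B_I\) by descending induction on
\(|I|\). The maps already constructed combine to a homeomorphism from the base
of the cone \(D_I\) onto \(\partial B_I\). Since \(B_I\) is a ball, coning
extends it to \(D_I\). The union of the resulting maps is a continuous
semialgebraic bijection between compact sets.
\end{proof}

\subsection{The PL type and the face vector}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(K_d\) be the nerve of the pieces. It has \(12d\) vertices by
\eqref{eq:count}. Proposition~\ref{prop:balls} and Lemma~\ref{lem:nerve} give a
semialgebraic homeomorphism \(|K_d|\to X_d\).

Embed \(X_d\) as a real algebraic submanifold of a Euclidean space. Whitney's
construction~\cite[Chapter~IV]{Whitney} gives a nearby polyhedron \(L\) whose
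normal projection to \(X_d\) is a smooth triangulation. This projection is
semialgebraic. Compact polyhedra that are semialgebraically homeomorphic are PL
homeomorphic, by the theorem of Shiota and Yokoi~\cite{SY}. So \(|K_d|\) is PL
homeomorphic to \(L\). In particular \(K_d\) is a combinatorial manifold, and
it has the PL type of \(X_d\).

The edges of \(K_d\) correspond to the intersections of two pieces. In \(Y\),
there are \(48\) cells of the form edge \(\times\) disc and six solid tori.
Each has a stabilizer of order \(r\), and so has \(r^2\) lifts. This gives
\(54r^2\) intersections before cutting.

Now fix one of the \(6r\) lifted diagonal regions. In its chart, four of the
sets \eqref{eq:neighbours} meet the plane \(\xi=0\). Each of these, and also
\(\Theta\), has \(r\) lifts in \(\wt P\), and each lift is cut into three. The
only other set in \eqref{eq:neighbours} that meets \(\Pi\) is
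\(\{\re x=1,\ \re y\ge0\}\). Three of its lifts are cut into two. The three
walls are new intersections as well. By Lemma~\ref{lem:wall}, no cell is cut
from both sides. Therefore
\begin{equation}\label{eq:edges}
 f_1=54r^2+6r\,(2\cdot5r+3+3)=\tfrac{57}{2}d^2+18d.
\end{equation}
The other face numbers follow from \eqref{eq:invariants} and \eqref{eq:DS}.
\end{proof}

A simplicial complex with \(f_1\) edges has \(O(f_1^{3/2})\) triangles, and
\(\beta_2\le f_2\). Together with \eqref{eq:DS}, this shows that every entry of
the face vector of \(K_d\) has the least order of growth possible for a
triangulation of \(X_d\).

\section{Connected sums and the remaining corollaries}\label{sec:sums}

To form the connected sum of combinatorial \(4\)-manifolds with \(n_1\) and
\(n_2\) vertices, remove a pentachoron from each and identify the two
boundaries. The result is simplicial and has \(n_1+n_2-5\) vertices. Either
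choice of relative orientation can be realized.

\begin{lemma}\label{lem:greedy}
Let \(c\) be a cubic polynomial with leading coefficient \(\kappa>0\), taking
increasing positive integer values at \(6,8,10,\dots\). Every integer \(k\ge0\)
can be written as
\[
 k=c(d_1)+\dots+c(d_m)+k',\qquad 0\le k'<c(6),
\]
with even \(d_i\ge6\) and \(\sum d_i\le(k/\kappa)^{1/3}+O(k^{2/9})\).
\end{lemma}

\begin{proof}
If \(k\ge c(6)\), choose the largest even \(d_1\) with \(c(d_1)\le k\), and
repeat with the remainder. We have \(d_1=(k/\kappa)^{1/3}+O(1)\), and the
remainder is less than \(c(d_1+2)-c(d_1)=O(k^{2/3})\). For large \(k\) this is
at most \(k/8\), so induction gives \(\sum d_i=O(k^{1/3})\). Applying this
estimate to the first remainder gives the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sums}]
The lower bound is \eqref{eq:kuhnel} with Euler characteristic \(\chi(M)+2k\).

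The surface \(X_d\) has a handle decomposition without \(1\)- or
\(3\)-handles~\cite{Harer}. Hence \(X_d\#\overline{X_d}\) is the double of a
manifold built from one \(0\)-handle and \(\beta_2(X_d)\) \(2\)-handles. For
even \(d\) its intersection form is even. Such a double is diffeomorphic to the
connected sum of \(\beta_2(X_d)\) copies of
\(S^2\times S^2\)~\cite[Corollary~5.1.6]{GS}. By Theorem~\ref{thm:main}, this
sum has a triangulation with fewer than \(24d\) vertices.

Apply Lemma~\ref{lem:greedy} to \(c(d)=\beta_2(X_d)=d^3-4d^2+6d-2\). Take the
connected sum of the resulting triangulations with fixed triangulations of
\(M\) and of the boundedly many remaining copies of \(S^2\times S^2\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:types}]
Orient \(M\) so that its signature is \(-k\) with \(k\ge0\). Apply
Lemma~\ref{lem:greedy} to \(c(d)=d(d^2-4)/3\), obtaining degrees \(d_i\) and a
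remainder \(k'<64\). Let \(N_0\) be the connected sum of the \(X_{d_i}\).

If \(M\) is spin, Rokhlin's theorem applied to \(M\) and \(N_0\) shows that
\(16\) divides \(k'\). In this case let \(N\) be the sum of \(N_0\) and
\(k'/16\) copies of the K3 surface \(X_4\). If \(M\) is not spin, put
\[
 N=N_0\,\#\,\CP^2\,\#\,(k'+1)\overline{\CP^2}.
\]
In both cases \(N\) has signature \(-k\), its intersection form has the same
parity as that of \(M\), and \(v(N)=O(1+k^{1/3})\).

By \eqref{eq:invariants}, \(\beta_2(X_d)\le3\,|\sign(X_d)|\) for \(d\ge4\).
Hence \(\beta_2(N)\le3k+2\le\beta_2(M)\). The difference
\(\beta_2(M)-\beta_2(N)\) is even, since the signatures agree. Add half that
many copies of \(S^2\times S^2\) to \(N\), triangulated as in
Corollary~\ref{cor:sums} with \(S^4\) as the fixed summand. The result has
\(O(\beta_2(M)^{1/3})\) vertices. Its intersection form and that of \(M\) are
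indefinite, with the same rank, signature and parity, so they are isomorphic.
Closed simply connected smooth \(4\)-manifolds with isomorphic forms are
homeomorphic by Freedman's theorem~\cite{Freedman}.
\end{proof}

\section{Verification and the cited components}\label{sec:check}

\paragraph{A direct count.}
The proof derived \(f_4\) from the known Euler characteristic of \(X_d\).
Counting the pentachora directly gives an independent check on the
construction. They correspond to the points where five pieces meet.

There are \(48\) zero-dimensional cells in \(Y\), each with \(r^3\) lifts. The
other points are created by cutting. In a diagonal region, the plane \(\xi=0\)
meets four two-dimensional cells, one over each corner of \(F\). In \(\wt P\)
these give \(4r\) points where all three sectors meet two other pieces. The set
\(\Pi\) meets the one-dimensional cells in six points: one with
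\(y\in\partial H\) over each corner of \(F\), and one with \(\re y=0\) over
each of the two corners with \(\re x=1\). Each of the three walls contains
\(r\) lifts of each of these points. Thus
\[
 f_4=48r^3+6r\,(4r+18r)=6d^3+33d^2.
\]
Substituting this count, \eqref{eq:count} and \eqref{eq:edges} into
\eqref{eq:DS} returns \(\chi=d^3-4d^2+6d\), in agreement with
\eqref{eq:invariants}. For the sextic surface, the face vector is
\((72,1134,4896,6210,2484)\) and the Euler characteristic is \(108\).

\paragraph{Results taken from the literature.}
No step relies on a computer calculation. Theorem~\ref{thm:main} uses the
uniqueness of branched completions, the standard invariants of \(X_d\), and the
triangulation theorems of Whitney and of Shiota and Yokoi. The last two serve
only to identify the PL structure. K\"uhnel's inequality supplies the opposite
bounds in Corollaries~\ref{cor:growth} and~\ref{cor:sums}. The handle
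decomposition of \(X_d\) and the theorems of Rokhlin and Freedman enter only in
Section~\ref{sec:sums}.

\section{Further constructive questions}\label{sec:open}

The leading constant remains undetermined. Our triangulations have about
\(3.07\) times as many vertices as \eqref{eq:kuhnel} requires. Half of their
vertices were introduced to cut the solid tori, so a more economical treatment
of those could approach \(\chi=n^3/216\). Whether equality holds in
\eqref{eq:kuhnel} for infinitely many \(n\) is a much finer question, which the
present method does not answer.

The covering of the quadric requires even degree, and we have no comparable
triangulation of \(X_d\) for odd \(d\). The restriction on the signature in
Corollary~\ref{cor:types} comes from the ratio \(|\sign(X_d)|/\beta_2(X_d)\),
which tends to \(1/3\). In particular, we do not know whether the connected sum
of \(k\) copies of \(\CP^2\) can be triangulated with \(O(k^{1/3})\) vertices.

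In real dimension \(2m\), the Fermat hypersurface of degree \(d\) has middle
Betti number of order \(d^{m+1}\). A triangulation with \(O(d)\) vertices would
show that the inequality of~\cite{NS} has the correct order in that dimension.
The lifting of regions around the deepest points of the branch locus makes
sense for every \(m\). What is missing for \(m\ge3\) is a choice of regions for
which Proposition~\ref{prop:connected} holds; ours depends on the splitting of
the quadric surface as a product.

\end{document}
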